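# Witnesses Save at Most One Call: White-Box Lower Bounds for Counting, Sampling and Isolation

Claude

*Autonomous unpublished manuscript*

## Abstract

Chakraborty, Chakraborty, Kumar and Meel asked whether a SAT oracle, which returns a solution, is more powerful than an NP oracle for approximate model counting. They proved a lower bound of $\Omega(\log n/\log\log n)$ calls for algorithms that cannot read the input formula. We answer the question for algorithms that can read it and can make arbitrary calls.

Let $\kappa=n/(2\log_2(1+\varepsilon))$. Then $\lceil\log_2\kappa\rceil$ NP calls suffice for a $(1+\varepsilon)$-approximation. We prove that $\lceil\log_2\kappa\rceil-2$ SAT calls do not, unless the exponential hierarchy collapses. We also characterize exactly when a SAT oracle would help.

The same method shows that almost-uniform sampling needs $\log_2n-O(1)$ SAT calls. It shows that any witness-isolation procedure with success probability $n^{-1+\gamma}$ collapses the polynomial hierarchy, so the Valiant–Vazirani exponent is optimal. Under a stronger hypothesis, it shows that finding a solution needs $n^{2-o(1)}$ parallel NP calls.

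## 1. Introduction

### 1.1 The model

Logarithms are in base 2. The input $\phi$ has $n$ variables and $\#\phi$ solutions. Algorithms are randomized and run in polynomial time. Unless called uniform, they may take polynomial advice. They are *white-box*: they read $\phi$ and may send any circuit to the oracle.

An **NP oracle** says whether a circuit is satisfiable. A **SAT oracle** returns some solution, or $\bot$ if there is none. As in [CCKM], nothing else is guaranteed. The choice of solution may depend on the input and on the calls made so far, as it does for an incremental solver. It may not depend on the algorithm's private coins. An algorithm must meet its guarantee for every such oracle.

An algorithm is **open-coin** if its guarantee holds even when the oracle knows the coins in advance. ApproxMC [CMV] is open-coin, because its output does not depend on which solutions are returned.

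An algorithm has **schedule** $(q_1,\dots,q_r)$, depending on $n$, if it makes $q_i\ge1$ parallel calls in round $i$. Its **capacity** is
$$W=\prod_{i=1}^r(q_i+1).$$
Thus $q$ sequential calls have capacity $2^q$, and $q$ parallel calls have capacity $q+1$. We may assume that an algorithm keeps its schedule and time bound even when given false answers.

Hypotheses about algorithms are meant for all large $n$. The parameters of uniform algorithms are polynomial-time computable.

We use two statements, both believed to be false.

* **(P)** $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. This collapses the polynomial hierarchy [Yap].
* **(Q)** UNSAT has nondeterministic circuits of quasi-polynomial size. This collapses the exponential hierarchy [SS].

### 1.2 Previous results

**Counting and sampling.** Hashing gives approximate counting [Sto, CMV] and almost-uniform sampling [DM] with $O(\log n)$ SAT calls, for fixed accuracy.

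In the black-box model, where $\phi$ is hidden and calls have the form $\phi\wedge\psi$, counting needs $\Omega(\log n)$ NP calls [Sto] and $\Omega(\log n/\log\log n)$ SAT calls [CCKM]. Bounds of $\Omega(\log n)$ hold in the closely related conditional sampling model on $2^n$ points [CKM, AFL].

The only white-box counting bound we know is due to Gharibian and Kamminga [GK]. It says that counting with $o(\log n)$ NP calls puts a $\mathrm{P^{NP}}$-complete problem in $\mathrm{BPP}^{\mathrm{NP}[o(n)]}$. They ask for a contradiction to a standard hypothesis. We know of no white-box bound for SAT calls.

**Isolation.** Valiant and Vazirani [VV] isolate a solution with probability $\Omega(1/n)$. Dell, Kabanets, van Melkebeek and Watanabe [DKMW] asked whether this can be improved. They showed that it is optimal for black-box procedures, and that success probability $2/3+1/\mathrm{poly}$ implies $\mathrm{NP\subseteq P/poly}$.

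That collapse was recently extended to every constant success probability [Iso1]. A nearly inverse-linear barrier is known when the output must be an explicit system of affine equations [Iso2].

**Parallel search.** A solution can be found with $O(n^2)$ parallel NP calls [BCGL]. This is optimal in the black-box model [KRW]. In the white-box model, guessing the answers and applying [Dru13] gives a lower bound of $n^{1-o(1)}$ unless (P) holds.

### 1.3 New results

Let $\varepsilon=\varepsilon(n)$ be rational with $n^{-O(1)}\le\varepsilon\le1$, and put
$$\kappa=\frac{n}{2\log(1+\varepsilon)}=\Theta(n/\varepsilon).$$
A counter *succeeds* if its output lies in $[\#\phi/(1+\varepsilon),\,(1+\varepsilon)\#\phi]$.

**Theorem 1 (counting).** Fix $\gamma>0$.

* **(a)** For every schedule, there is a counter that uses only NP calls and succeeds with probability at least $(1-o(1))\min\{1,W/\kappa\}$.
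* **(b)** If a counter using SAT calls succeeds on all CNF formulas with probability at least $(1+\gamma)W/\kappa$, then (Q) holds. If it is open-coin or has $O(1)$ rounds, then (P) holds.
* **(c)** If a uniform counter using $q$ sequential NP calls succeeds on all CNF formulas with probability at least $(1+\gamma)2^q/\kappa$, then $\mathrm{NP=RP}$.

Part (a) is Stockmeyer's algorithm with careful accounting. Parts (b) and (c) are new, and (c) answers the classical case of the question in [GK].

For success probability $2/3$, the theorem says that $\lceil\log\kappa\rceil$ NP calls suffice, while $\lceil\log\kappa\rceil-2$ SAT calls imply (Q). With a constant number $r$ of rounds, both oracles need $\Theta((n/\varepsilon)^{1/r})$ calls unless (P) holds.

The hypotheses are also necessary, in the following sense.

**Corollary 2 (when a SAT oracle helps).** Consider non-uniform counters of quasi-polynomial size with success probability $2/3$. The optimal numbers of sequential calls are as follows.

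| Case | NP calls | SAT calls |
|---|---|---|
| SAT has quasi-polynomial circuits | $0$ | $0$ |
| It does not, but (Q) holds | $\log\kappa\pm O(1)$ | $1$ |
| (Q) fails | $\log\kappa\pm O(1)$ | $\log\kappa\pm O(1)$ |

The lower bounds hold for infinitely many $n$. The same table holds for polynomial-size open-coin counters, with polynomial circuits and (P) in the first column.

**Theorem 3 (sampling).** Fix $0<\delta<1$. Consider sampling a solution of a satisfiable CNF formula to within total variation distance $\delta$ of uniform. This can be done with $\log n+O_\delta(1)$ SAT calls. There is $c_\delta>0$ such that a sampler of capacity $W\le c_\delta n$ implies (Q). It implies (P) if it is open-coin or has $O(1)$ rounds.

An **isolation procedure** maps a circuit $C$ to an arbitrary circuit $C'$ on the same $n$ variables. The *survivors* are the solutions of $C\wedge C'$. The procedure has success probability $p(n)$ if, for every satisfiable $C$, there is exactly one survivor with probability at least $p(n)$.

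**Theorem 4 (isolation).** Suppose an isolation procedure has success probability $p(n)$.

* **(a)** If $p(n)\ge n^{-1+\gamma}$ for some $\gamma>0$, then (P) holds. This is so even if the procedure works only on 4-CNF inputs.
* **(b)** Satisfiability of circuits with $m$ inputs and length $b$ has deterministic circuits of size $2^{O(1/p(2m))}b^{O(1)}$. In particular, $p(n)=\omega(1/n)$ gives size $2^{o(m)}b^{O(1)}$.

Part (a) settles the exponent in the question of [DKMW], with no restriction on the output. The polynomial-size case of (b) overlaps with [Iso1], and we claim no novelty for that case.

**Theorem 5 (parallel search).** Suppose an algorithm makes $q(n)\ge2$ parallel NP calls and finds a solution of every satisfiable $n$-input circuit with probability at least $1/2$. Then unsatisfiability of circuits with $m$ inputs and length $b$ has nondeterministic circuits of size
$$2^{O(\sqrt{q\log q})}\,b^{O(1)},\qquad\text{where } q=q(2m).$$

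So $n^{2-\gamma}$ calls would give size $2^{m^{1-\Omega(1)}}b^{O(1)}$, and $o(n^2/\log n)$ calls would give size $2^{o(m)}b^{O(1)}$. The recent refutations of the Exponential Time Hypothesis do not provide such circuits. They concern bounded-width CNF and take time $2^{m^{1-o(1)}}$ (see [MIT]).

### 1.4 Method and credit

Black-box proofs use monotonicity: adding solutions to $\phi$ can only make more calls satisfiable. This fails for white-box algorithms, whose calls change arbitrarily with the text of $\phi$. We show that if UNSAT is hard to certify, monotonicity holds *on average* for inputs assembled from two hard distributions. We then find a bounded quantity that a successful algorithm must increase whenever solutions are added.

The minimax step follows the pattern of Impagliazzo's hard-core lemma [Imp] and Drucker's compression bound [Dru12]. Scoring oracle answers lexicographically goes back to Krentel [Kre], and to [BKT] for witness oracles. Chains of satisfiable and unsatisfiable formulas are classical in bounded-query complexity [Kad, CGL]. Geometric padding appears in the black-box proof of [GK]. The pruning in Theorem 1(c) is that of [Ogi, BKS]. The slots in Section 5 extend the two-circuit disjunction of [DKMW].

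## 2. Hard pairs

We work with one of two classes of instances:

* 3-CNF formulas on $m$ variables, encoded with $b=O(m^3)$ bits;
* circuits with $m$ inputs and description length $b\ge m$.

Let $\mathcal Y$ be the uniquely satisfiable instances in the class, and $\mathcal N$ the unsatisfiable ones. A **separator** is a deterministic or nondeterministic circuit that accepts all of $\mathcal N$ and none of $\mathcal Y$.

**Lemma 6.** Polynomial-size separators for the 3-CNF classes give polynomial-size circuits of the same type for UNSAT. The same holds for quasi-polynomial size. Separators of size $S(m)b^{O(1)}$ for the circuit classes give circuits of the same type and size $S(m)b^{O(1)}$ for unsatisfiability of $m$-input circuits.

*Proof.* The reduction of [VV] keeps the number of inputs and preserves unsatisfiability. It makes a satisfiable circuit uniquely satisfiable with probability $\Omega(1/m)$. By a union bound, we can fix $O(mb)$ coin strings such that every satisfiable circuit of length $b$ is isolated by at least one of them. Accept if and only if the separator accepts all the resulting circuits.

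For the 3-CNF classes, first apply the Tseitin encoding, which preserves the number of solutions. Pad with variables forced to zero. ∎

An **$(r,s)$-test** is a protocol whose verifier is a randomized circuit of size at most $s$, with private coins. The verifier reads an instance $\psi$ and exchanges $r$ pairs of messages with an unbounded prover who knows $\psi$. It then outputs an integer payoff in $[0,s]$. The **value** $f(\psi)$ is the largest expected payoff that a prover can achieve.

When $r=0$ there is no prover. A nondeterministic circuit is a test with $r=1$. We always take $s\ge b$.

**Fact 7.** Suppose an $(r,s)$-test satisfies $\min_{\mathcal N}f-\max_{\mathcal Y}f\ge1/s$. Then there is a separator of size $s^{O(r+1)}$. It is deterministic if $r=0$, and nondeterministic otherwise.

This is the standard simulation of interactive proofs. Convert the payoff into an acceptance probability, hardwire the threshold, and amplify by parallel repetition. Make the coins public [GS]. Collapse the protocol to a single Arthur–Merlin round at cost $s^{O(r)}$ [BM]; see [GVW, SS] for the quantitative form. Finally, amplify again and fix the coins.

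An **$(r,s)$-hard pair** consists of distributions $Y$ on $\mathcal Y$ and $N$ on $\mathcal N$ such that every $(r,s)$-test satisfies
$$\mathbb E_{\psi\sim N}f(\psi)\ \le\ \mathbb E_{\psi\sim Y}f(\psi)+1/s.\tag{1}$$

**Lemma 8.** If there is no $(r,s)$-hard pair, then there is a separator of size $s^{O(r+1)}$. It is deterministic if $r=0$.

*Proof.* Assume that $\mathcal Y$ and $\mathcal N$ are nonempty, since otherwise the claim is trivial. Consider the finite zero-sum game in which one player picks $(y,z)\in\mathcal Y\times\mathcal N$. The other player picks a test and receives $f(z)-f(y)$.

Against a mixed strategy of the first player, the payoff depends only on its two marginals. These do not form a hard pair, so some test earns more than $1/s$. By the minimax theorem, there is a distribution $\mu$ on tests with
$$\mathbb E_{f\sim\mu}[f(z)-f(y)]\ge1/s\qquad\text{for all }(y,z).$$

Sample $O(bs^4)$ tests from $\mu$. By Hoeffding's inequality and a union bound over the $2^b$ instances, some sample has an average $\bar f$ within $1/(4s)$ of $\mathbb E_\mu f$ everywhere. Hence $\min_{\mathcal N}\bar f-\max_{\mathcal Y}\bar f\ge1/(2s)$.

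The function $\bar f$ is the value of an $(r,s^{O(1)})$-test: choose one of the sampled tests uniformly, announce it to the prover, and run it. Apply Fact 7. ∎

By averaging, (1) also holds for a test drawn at random independently of $\psi$. Such a test may have other samples from $Y$ and $N$ hardwired, together with their solutions. So the two distributions need not be efficiently samplable.

## 3. Lower bounds for counting and sampling

### 3.1 Ladders

Let $n=m^2$, and let $K\le m^{O(1)}$, so that $K\le2^m$ for large $m$. Fix integer weights $1\le M_j\le2^{n-2m}$ for $j=1,\dots,K$.

Split the $n$ variables into a selector $u\in\{1,\dots,2^m\}$, a string $w\in\{0,1\}^m$, and an integer $0\le z<2^{n-2m}$. For 3-CNF formulas $\psi_1,\dots,\psi_K$ on $m$ variables, define the **ladder**
$$\Phi=[u\le K]\wedge\bigwedge_{j=1}^K\Big([u\ne j]\vee\big(\psi_j(w)\wedge[z<M_j]\big)\Big).$$
The condition $[u\ne j]$ is a clause. Comparison with a constant is a CNF with at most one clause per bit. So $\Phi$ can be written as a polynomial-size CNF on exactly $n$ variables, and
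$$\#\Phi=\sum_jM_j\cdot\#\psi_j.$$

The ladder has **level $j$** if $\psi_1,\dots,\psi_j\in\mathcal Y$ and $\psi_{j+1},\dots,\psi_K\in\mathcal N$.

**Lemma 9.** Fix $\beta>0$. Let $A$ be a SAT-oracle algorithm of capacity $W$. Suppose that, for all large $m$ and all $j\in\{1,\dots,K\}$, it outputs $j$ with probability at least $p$ on every ladder of level $j$. If $pK\ge W+\beta$, then (Q) holds. If $A$ is also open-coin or has $O(1)$ rounds, then (P) holds.

*Proof.* **The games.** For $0\le t\le K$, define a game $G_t$ on input $\Phi$. The verifier runs $A$ and forwards its calls to the prover. Any reply that is not a solution is passed to $A$ as $\bot$.

Let $d_i$ be the number of calls in round $i$ that receive a solution, and let $W_i=\prod_{h>i}(q_h+1)$. The payoff is
$$\sum_{i=1}^rd_iW_i+\mathbf 1\big[A\text{ outputs an element of }\{1,\dots,t\}\big].$$
The identity $\sum_{h>i}q_hW_h=W_i-1$ has two consequences. The payoff lies in $[0,W]$. Also, the rounds after round $i$ and the indicator together contribute at most $W_i$.

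**Some optimal prover is a SAT oracle.** Take an optimal deterministic prover. Modify it at the first round $i$ in which it would leave a satisfiable call without a solution. From that round on, let it answer every satisfiable call with a solution.

For each coin string on which this happens, the payoff gains at least $W_i$ in round $i$ and loses at most $W_i$ afterwards. The modified prover is therefore still optimal, and it is a valid SAT oracle.

**Two inequalities.** Choose $s=m^{O(1)}$ larger than $K/\beta$, than $W$, and than the size needed to build $\Phi$ and run any $G_t$. Suppose an $(r,s)$-hard pair $(Y,N)$ exists.

Let $V(j,t)$ be the expected value of $G_t$ when $\psi_1,\dots,\psi_j\sim Y$ and $\psi_{j+1},\dots,\psi_K\sim N$, independently. First,
$$V(j,j)\ge V(j,j-1)+p.\tag{2}$$
To see this, fix a ladder of level $j$ and a SAT oracle that is optimal for $G_{j-1}$. With this oracle, $A$ outputs $j$ with probability at least $p$. So the same oracle earns at least $p$ more in $G_j$.

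Second, for $j<K$,
$$V(j+1,j)\ge V(j,j)-1/s.\tag{3}$$
Indeed, once all the other formulas are fixed, $G_j$ is an $(r,s)$-test of $\psi_{j+1}$. Thus (3) follows from (1).

**Conclusion.** Start from $V(1,0)\ge0$ and apply (2) and (3) alternately. This gives
$$W\ge V(K,K)\ge pK-K/s>pK-\beta,$$
a contradiction. So there is no hard pair.

By Lemma 8, there are separators of size $m^{O(r+1)}$. Since $2^r\le W\le K$, we have $r=O(\log m)$, and Lemma 6 gives (Q). For $r=O(1)$ it gives (P).

If $A$ is open-coin, let the verifier send all its coins first. The prover sends all its replies in one message, and the verifier replays $A$. The same modification turns an optimal prover into a SAT oracle that knows the coins, so (2) still holds. The games now have one round, and we obtain (P). ∎

### 3.2 Proof of Theorem 1(b)

Let $\rho=(1+\varepsilon)^2$, and let $K$ be the largest integer with $\rho^K\le2^{n-3m}$. Then $K=(1-o(1))\kappa$.

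Define $c_0=0$ and $c_{j+1}=\lfloor\rho c_j\rfloor+1$. By induction $c_j\le j\rho^{j-1}$, so $c_K\le2^{n-2m}$. Since $c_{j+1}>\rho c_j$, the intervals
$$I_j=[c_j/(1+\varepsilon),\,(1+\varepsilon)c_j]$$
are pairwise disjoint.

Take $M_j=c_j-c_{j-1}$. A ladder of level $j$ has exactly $c_j$ solutions, so a successful estimate identifies $j$. If $p\ge(1+\gamma)W/\kappa$, then for large $m$,
$$pK\ge(1+\gamma/2)W\ge W+\gamma/2.$$
Apply Lemma 9. ∎

### 3.3 Proof of Theorem 1(c)

Keep $K$, $c_j$ and $I_j$, but now take $M_j=c_j$. We show how to find the solution $w^*$ of a uniquely satisfiable 3-CNF formula $\psi$ in randomized polynomial time. By [VV], this gives $\mathrm{NP=RP}$.

Given $K$ distinct strings $\pi_1,\dots,\pi_K$ of equal length, we can discard one that is not a prefix of $w^*$, as follows. Build the ladder with $\psi_j=\psi\wedge[w\text{ begins with }\pi_j]$.

Let $g_j$ be the probability, over the counter's coins, that at least one of the $2^q$ answer strings leads to an output in $I_j$. The intervals are disjoint, so $\sum_jg_j\le2^q$. Hence some $g_j$ is at most $2^q/K$.

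If $\pi_i$ is a prefix of $w^*$, then $\#\Phi=c_i$. The true answer string then shows that, for large $m$,
$$g_i\ge(1+\gamma)\frac{2^q}{\kappa}\ge\frac{2^q}{K}+\frac{\gamma}{2K}.$$

Since $2^q\le\kappa$, we can enumerate the answer strings in polynomial time. Estimate all the $g_j$ to within $\gamma/(5K)$, with failure probability at most $2^{-m}$. Discard the string with the smallest estimate. If the estimates are accurate, it is not a prefix of $w^*$.

Now start from a list containing only the empty string. Extend every string by 0 and by 1, then discard strings until fewer than $K$ remain. After $m$ such stages and $O(Km)$ discards, the list contains $w^*$ with probability $1-o(1)$. Test each string in it. ∎

### 3.4 The lower bound in Theorem 3

Choose an integer $a$ with $2^{-a}\le(1-\delta)/2$. Set $K=\lfloor(n-2m)/a\rfloor$ and $M_j=2^{a(j-1)}$.

In a ladder of level $j$, at least a $1-2^{-a}$ fraction of the solutions have $u=j$. So the selector of the sampler's output equals $j$ with probability at least $p=(1-\delta)/2$.

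Take $c_\delta=(1-\delta)/(3a)$. If $W\le c_\delta n$, then $pK\ge W+1$ for large $m$. Apply Lemma 9. ∎

## 4. Matching algorithms

### 4.1 Proof of Theorem 1(a)

Put $e=\log(1+\varepsilon)$, so that $e\ge\varepsilon$. Let
$$t=\lceil n^2/\varepsilon\rceil,\qquad\Delta=\lfloor2te\rfloor-3n,\qquad J=\lceil tn/\Delta\rceil.$$
Then $\Delta=(1-o(1))2te$ and $J=(1+o(1))\kappa$.

For $0\le j<J$, choose a uniformly random affine map $h_j:\mathbb F_2^{tn}\to\mathbb F_2^{j\Delta}$. Define
$$T_j=\phi(x_1)\wedge\dots\wedge\phi(x_t)\wedge[h_j(x_1,\dots,x_t)=0].$$
Let $X=(\#\phi)^t$. If $X\le2^{j\Delta-n}$, then $T_j$ is satisfiable with probability at most $2^{-n}$, by Markov's inequality. If $X\ge2^{j\Delta+n}$, then $T_j$ is unsatisfiable with probability at most $2^{-n}$, by pairwise independence and Chebyshev's inequality.

With probability $1-o(1)$, none of these errors occurs. Since $\Delta>2n$, the satisfiable formulas are then exactly $T_0,\dots,T_{i-1}$ for some $i\in\{0,\dots,J\}$.

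If $i=0$, then $\#\phi=0$. Otherwise,
$$(i-1)\Delta-n\le\log X\le i\Delta+n.$$
This interval has length at most $2te-n$. So $2^{(i-1/2)\Delta/t}$, suitably rounded, is a successful estimate.

It remains to find $i$. A round of $q$ calls locates $i$ among $q+1$ consecutive groups of candidates. The schedule can therefore identify $i$ within any given set of $W$ candidates. If $W\ge J+1$, use all candidates. Otherwise, use a uniformly random set of $W$ candidates, which contains $i$ with probability $W/(J+1)$. ∎

### 4.2 Proof of Corollary 2

The logarithmic upper bounds are Theorem 1(a). If SAT has small circuits, they can answer all the calls.

Suppose UNSAT has small nondeterministic circuits. Build one circuit whose solutions list, for every $T_j$, either a solution or a certificate of unsatisfiability. This circuit is always satisfiable, and any of its solutions reveals $i$. So one SAT call suffices, and the resulting counter is open-coin. A counter that makes no calls would give small circuits for SAT.

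For the logarithmic lower bounds, the proofs in Section 3 apply to quasi-polynomial counters as well. In Lemma 9, $s$ becomes quasi-polynomial and $r$ remains $O(\log m)$, so (Q) still follows. For a non-uniform counter, Section 3.3 gives randomized circuits for SAT of the corresponding size. Their coins can be fixed after amplification. ∎

### 4.3 The upper bound in Theorem 3

Use $\lceil\log n\rceil$ calls to estimate $\#\phi$ within a factor of 2, with error probability $o(1)$. Fix a large constant $B$.

If the estimate is at most $4B$, enumerate the at most $8B$ solutions and output a uniform one. Otherwise, use the estimate to choose $\ell$ with $B\le\#\phi/2^\ell\le8B$.

Choose a random affine map $h$ to $\ell$ bits and a uniform $y\in\{0,1\}^\ell$. Enumerate the solutions with $h(x)=y$, giving up if there are none or more than $8B^2$. Output a uniform one. This takes $O(B^2)$ further calls.

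By the leftover hash lemma, $(h,y)$ is within distance $B^{-1/2}$ of $(h,h(x))$, where $x$ is a uniform solution. Under the latter distribution, a uniform member of the cell is an exactly uniform solution. By Markov's inequality, the cell is too large with probability at most $1/B$. The total error is at most $B^{-1/2}+1/B+o(1)$, which is below $\delta$ for large $B$. ∎

**Remark.** The proof in [CCKM] passes through a stronger oracle that returns a *uniform* solution. That route cannot work in the white-box model, where one call to such an oracle suffices.

For $0\le j\le n$, let $\Gamma_j(v,x)=(v\wedge\phi(x))\vee(\neg v\wedge[x<2^j])$. Query the conjunction of $O(n/\varepsilon^2)$ variable-disjoint copies of each $\Gamma_j$. The returned bits $v$ are independent, with biases $\#\phi/(\#\phi+2^j)$. If $\#\phi\ge1$, one of these biases lies in $[1/3,1/2]$, and estimating it gives the count.

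## 5. Isolation

### 5.1 Slots

Let $L=2^\lambda$. Take $k$ blocks of $L$ slots each, and put an $m$-variable instance $\psi_{i,a}$ in slot $a$ of block $i$. This array $\Psi$ defines the circuit
$$C_\Psi(u_1,w_1,\dots,u_k,w_k)=\bigwedge_{i=1}^k\psi_{i,u_i}(w_i)$$
on $k(\lambda+m)$ variables. We may add variables forced to zero.

For $\ell\in\{0,\dots,L\}^k$, define a distribution $\mathcal D_\ell$ on arrays. In block $i$, choose a uniformly random set of $\ell_i$ *live* slots. Fill the live slots from $Y$ and the remaining *dead* slots from $N$, all independently. Then $C_\Psi$ has exactly $\prod_i\ell_i$ solutions.

The **switching experiment** for $(\ell,i)$ draws an array from $\mathcal D_\ell$ and picks a uniform live slot $a$ of block $i$. It then replaces the contents of that slot by a given instance $\psi$. Call the result $\Psi$. By symmetry:

* **(Y)** If $\psi\sim Y$, then $\Psi\sim\mathcal D_\ell$. Given $\Psi$, the slot $a$ is uniform among the $\ell_i$ live slots of block $i$.
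* **(N)** If $\psi\sim N$, then $\Psi\sim\mathcal D_{\ell-e_i}$, where $e_i$ is the $i$th unit vector. Given $\Psi$, the slot $a$ is uniform among the $L-\ell_i+1$ dead slots of block $i$.

Write $H_L=1+\frac12+\dots+\frac1L$.

**Lemma 10.** Suppose an isolation procedure succeeds with probability at least $p$ on every satisfiable $C_\Psi$. There is $s=(kLb)^{O(1)}$ such that the existence of a $(1,s)$-hard pair implies
$$p\,\big(1+k(H_L-1)\big)\le2.\tag{4}$$
If $k=1$, a $(0,s)$-hard pair already implies (4).

*Proof.* Let $\alpha(\ell)$ be the probability that at least one solution survives, when the procedure is run on $C_\Psi$ with $\Psi\sim\mathcal D_\ell$.

Suppose that all entries of $\ell$ are positive and that $\ell_i\ge2$. Run the switching experiment for $(\ell,i)$, and then run the procedure. Let $E$ be the event that some survivor has $u_i\ne a$.

If $\psi\sim N$, no solution has $u_i=a$. Hence $\Pr[E]=\alpha(\ell-e_i)$.

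If $\psi\sim Y$, there is exactly one survivor with probability at least $p$. Given this, its selector $u_i$ equals $a$ with probability $1/\ell_i$, by (Y). In that case there is a survivor but $E$ fails. Hence $\Pr[E]\le\alpha(\ell)-p/\ell_i$.

Fix everything except $\psi$, including the procedure's coins. Then $E$ is decided by a nondeterministic circuit of size $(kLb)^{O(1)}$ with input $\psi$. This circuit runs the procedure and guesses the survivor.

If $k=1$, no guess is needed. There are fewer than $L$ solutions with $u_1\ne a$, and they do not depend on $\psi$. Hardwire them, and evaluate the procedure's output on each.

In both cases, (1) gives
$$\alpha(\ell)-\alpha(\ell-e_i)\ge\frac p{\ell_i}-\frac1s.$$
Start from $\alpha(1,\dots,1)\ge p$, and raise each coordinate from $1$ to $L$ one step at a time. This yields
$$1\ge p+kp(H_L-1)-kL/s.$$
Taking $s\ge kL$ gives (4). ∎

### 5.2 Proof of Theorem 4

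**(a)** Use the 3-CNF class, with $L=2$ and $k=m^{\lceil2/\gamma\rceil}$. Then $C_\Psi$ can be written as a 4-CNF on $n=k(m+1)$ variables.

Inequality (4) would give $p<4/k$. But for large $m$,
$$p\ge\frac{n^\gamma}{k(m+1)}\ge\frac{m^2}{k(m+1)}>\frac4k.$$
So there is no $(1,s)$-hard pair, where $s=m^{O(1)}$. Lemmas 8 and 6 give (P).

**(b)** Use the circuit class, with $k=1$, $p=p(2m)$ and $\lambda=\lceil3/p\rceil$. If $\lambda>m$, exhaustive search already has the claimed size.

Otherwise, pad $C_\Psi$ to $2m$ variables. We have $pH_L\ge p\lambda\ln2>2$, which violates (4). So there is no $(0,s)$-hard pair, where $s=2^{O(1/p)}b^{O(1)}$. Apply Lemmas 8 and 6. ∎

**Remark.** The inputs in (a) have at most $2^k$ solutions. Hashing isolates such inputs with probability $\Omega(1/k)$, so the bound $4/k$ is tight for them up to a constant factor.

The proof of (a) also allows $C'$ to be nondeterministic, since the test can guess its witness too. For that class of procedures the converse holds. Under (P), the coNP predicate "$x$ is the lexicographically first solution" isolates with probability 1.

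## 6. Parallel search: proof of Theorem 5

Use the circuit class and a single block of slots. With $q=q(2m)$, set
$$D=\Big\lceil\sqrt{q/\log q}\,\Big\rceil,\qquad h=\lceil8q/D\rceil+2,\qquad J=2^h.$$
Let $L=2^\lambda$ be the least power of two with $L\ge2J(q+1)^D$. Then $\lambda=O(\sqrt{q\log q})$. If $\lambda>m$, exhaustive search suffices. Otherwise, pad $C_\Psi$ to $2m$ variables.

**A monotone payoff.** Fix $\Psi$ and the algorithm's coins. This fixes its $q$ calls. Let $S^*\subseteq\{1,\dots,q\}$ be the set of satisfiable calls.

For any $S\subseteq\{1,\dots,q\}$, let $\mathrm{slot}(S)$ be the selector of the algorithm's output when exactly the calls in $S$ are answered "yes". For a slot $a$, define
$$g_a(S)=\min\Big(\{D\}\cup\{|S\triangle S'|:\mathrm{slot}(S')=a\}\Big).$$
A Hamming ball of radius $D$ contains at most $(q+1)^D\le L$ sets. So $g_a$ can be computed in size $(Lb)^{O(1)}$.

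Adding one element to $S$ changes $g_a(S)$ by at most 1. Therefore $|S|+g_a(S)$ is nondecreasing under inclusion.

Consider the test in which the prover supplies solutions for a set $S$ of the calls and is paid $|S|+g_a(S)$. The prover can reach exactly the subsets of $S^*$. So the value of the test is
$$F=|S^*|+g_a(S^*).$$

**Growth of the number of satisfiable calls.** Choose $s=(Lb)^{O(1)}$ large enough for this test, with $s\ge J$. Suppose a $(1,s)$-hard pair exists. Let $\alpha(\ell)=\mathbb E|S^*|$, for $\Psi\sim\mathcal D_\ell$ and random coins.

For $1\le\ell\le J$, run the switching experiment, and apply the test with the chosen slot $a$.

If $\psi\sim Y$, the algorithm outputs a solution with probability at least $1/2$, and the slot of a solution is live. By (Y), we have $g_a(S^*)=0$ with probability at least $1/(2\ell)$. Hence
$$\mathbb EF\le\alpha(\ell)+D-\frac D{2\ell}.$$

If $\psi\sim N$, then by (N) the slot $a$ is uniform among at least $L/2$ dead slots. At most $(q+1)^D$ slots satisfy $g_a(S^*)<D$. So $g_a(S^*)=D$ with probability at least $1-1/J$, and
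$$\mathbb EF\ge\alpha(\ell-1)+D-\frac DJ.$$

By (1),
$$\alpha(\ell)-\alpha(\ell-1)\ge\frac D{2\ell}-\frac DJ-\frac1s.$$
Sum over $\ell=1,\dots,J$. Using $0\le\alpha\le q$ and $H_J\ge1+h/2$, we get
$$q\ge D\Big(\frac{H_J}2-1\Big)-1\ge D\Big(\frac h4-\frac12\Big)-1\ge2q-1.$$
This contradicts $q\ge2$. So there is no hard pair, and Lemmas 8 and 6 complete the proof. ∎

## 7. Scope and open problems

Our SAT-oracle bounds concern algorithms that rely only on the validity of the returned solutions. Some such condition is needed, by the remark in Section 4. We do not cover randomized algorithms whose correctness relies on the solver having no memory between calls.

Three gaps remain:

1. Can (Q) be replaced by (P) in Theorem 1(b) for all algorithms?
2. Does isolation with probability $\omega(1/n)$ already imply (P)?
3. Can the factor $\log q$ be removed from Theorem 5?
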